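\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}\newcommand{\JJ}{\mathcal J}
\newcommand{\VV}{\mathbb V}
\newcommand{\MM}{\mathscr M}\newcommand{\Sh}{\mathscr S}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
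\newcommand{\fg}{\mathfrak g}
\newcommand{\by}{\mathbf y}\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\GSp}{GSp}

\title[Zilber--Pink at bounded height]{Zilber--Pink at bounded height for semiabelian families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a subvariety over $\Qbar$ of a universal semiabelian variety, or of
a mixed Shimura subquotient of one. We prove the Zilber--Pink conjecture for
the points of $X$ of bounded height: those lying on atypical subvarieties are
not Zariski dense. The dimension of $X$ and the special subvarieties are
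arbitrary. It follows that Pink's conjecture on subgroups of semiabelian
schemes, as corrected by Gu--Huang, holds at bounded height for all subgroups
of the fibres. For nondegenerate $X$ and special subvarieties dominating the
pure part, we also prove the required height bound and obtain non-density
unconditionally. The proof combines a polynomial bound for the height of the
Mumford--Tate group of a $1$-motive, a counting theorem for moving Hodge loci,
and mixed Ax--Schanuel.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Zilber and Pink \cite{Zilber,Pink05} contains the
Manin--Mumford, Mordell--Lang and Andr\'e--Oort statements. It predicts that
the intersections of excess dimension between a variety and the special
subvarieties of its ambient space are not Zariski dense. In an abelian variety
over $\Qbar$, Habegger--Pila proved non-density of unlikely intersections at
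bounded height, and at all heights for nondegenerate subvarieties
\cite[Theorem~1.3]{HP}. The preprint \cite{OpenAI} removes the remaining
restriction. For pure Shimura varieties, Daw--Ren reduced the conjecture to
several arithmetic hypotheses, among them a lower bound for Galois orbits
\cite{DR}; see also Daw--Orr \cite{DO}.

For families of groups, much less is available in higher dimension.
Gao--Habegger proved relative Manin--Mumford for abelian schemes \cite{GH}.
Nguyen-Dang extended it to semiabelian schemes \cite{ND}, where Ribet sections
enlarge the list of exceptions \cite{BE}. Barroero--Capuano--Ge--Tropeano
passed from torsion points to flat subgroup schemes, for nondegenerate
subvarieties of abelian schemes \cite{BCGT}. The paper \cite{ND} leaves open
the corresponding question for subgroups of semiabelian schemes,
\cite[Conjecture~6.15]{GuHuang}. That question involves subgroups which exist
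only in exceptional fibres, and so it brings in the special subvarieties of the
base. We treat all special subvarieties at once.

\subsection{The Zilber--Pink theorem at bounded height}
Let $\MM_{g,r}$ be the universal semiabelian variety with principally
polarized abelian part of dimension $g$ and toric rank $r$. It is a mixed
Shimura variety \cite{Pink90,BE}. We call a connected mixed Shimura variety
\emph{of semiabelian type} if its datum is a quotient of a subdatum of the
datum of some $\MM_{g,r}$. Examples are Shimura varieties of Hodge type, their
Kuga families, Poincar\'e torsors over these, and moduli spaces of $1$-motives.

Write $\langle X\rangle$ for the smallest special subvariety containing an
irreducible subvariety $X$. An irreducible component $Y$ of $X\cap T$, with
$T\subseteq\langle X\rangle$ special, is \emph{atypical} if
\[
 \dim Y>\dim X+\dim T-\dim\langle X\rangle .
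\]
The symbol $\hgt$ denotes the Weil height for a locally closed embedding in
projective space. The sets of bounded height do not depend on the embedding,
and morphisms carry them to sets of bounded height.

\begin{theorem}[Zilber--Pink at bounded height]\label{thm:main}
Let $X$ be an irreducible closed subvariety over $\Qbar$ of a mixed Shimura
variety of semiabelian type. For every $R$, the set
\[
 \{x\in X(\Qbar):\ \hgt(x)\le R,\ x\text{ lies on an atypical subvariety of }X\}
\]
is not Zariski dense in $X$.
\end{theorem}

The degrees of the points are unrestricted. Finite Shimura morphisms do not
affect the statement, so it holds for every Shimura variety of abelian type.

For a point $x$ of a semiabelian scheme, let $\rho(x)$ be the codimension of
the Zariski closure of $\Z x$ in the fibre through $x$. As in
\cite[Definition~2.1]{ND}, a subvariety is \emph{relatively nonspecial} if it
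lies in no proper special subvariety of the scheme dominating the base.

\begin{corollary}[Pink's conjecture at bounded height]\label{cor:pink}
Let $\G\to S$ be a semiabelian scheme over a smooth irreducible
quasi-projective variety over $\Qbar$. Let $X\subseteq\G$ be closed,
irreducible, dominating $S$, and relatively nonspecial. For every $R$, the
points $x\in X(\Qbar)$ with $\hgt(x)\le R$ and $\rho(x)>\dim X$ are not
Zariski dense in $X$.
\end{corollary}

These results stop short of the full Zilber--Pink conjecture. They show that
over $\Qbar$ the only thing missing is an upper bound for heights, which we
obtain only in the situation described next. We also make no claim about the
relative Bogomolov conjecture, the other question left open in \cite{ND}.

\subsection{Height bounds and unconditional consequences}
Let $\Sh$ be attached to a subdatum of $\MM_{g,r}$, with generic Mumford--Tate
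group $P$. A special subvariety of $\Sh$ is \emph{horizontal} if it has the
same image as $\Sh$ in the Siegel variety $\mathscr A_g$. Flat subgroup schemes
and Ribet loci give examples. For a connected rational normal subgroup
$N\lhd P$, let $q_N$ be the quotient Shimura morphism. Let $v(P/N)$ be the
relative dimension of its target over the associated pure Shimura variety. We
say that $X$, with $\langle X\rangle=\Sh$, is \emph{nondegenerate} if
\begin{equation}\label{eq:nondeg}
 \dim q_N(X)\ge\min\{\dim X,\ v(P/N)\}\qquad\text{for every }N.
\end{equation}

\begin{theorem}[Horizontal intersections]\label{thm:horizontal}
Let $X\subseteq\Sh$ be nondegenerate and defined over $\Qbar$. There are a
proper closed $Z\subsetneq X$ and a number $R$ with the following property. If
$x\in X(\Qbar)\setminus Z$ lies on a horizontal special subvariety $T$ with
$\codim T\ge\dim X$, then
\[
 \hgt(x)\le R,\qquad \codim T=\dim X,\qquad \langle x\rangle=T.
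\]
In particular, the algebraic points of $X$ on horizontal special subvarieties
of codimension greater than $\dim X$ are not Zariski dense.
\end{theorem}

The height bound is a mixed analogue of theorems of Habegger, K\"uhne and Ge
\cite{Hab,Kuehne,Ge}, and the non-density is a mixed analogue of the theorem of
\cite{BCGT}. The equality $\langle x\rangle=T$ says that a likely intersection
acquires no further Hodge class.

Condition \eqref{eq:nondeg} is automatic under maximal variation. Call an
algebraic subgroup of a fibre $\G_s$ \emph{horizontal} if the identity
component of its image in the abelian quotient $\A_s$ is a specialization of an
abelian subvariety of the geometric generic fibre $\A_{\bar\eta}$. The subgroup
itself need not extend over the base.

\begin{corollary}\label{cor:maxvar}
In the setting of Corollary~\ref{cor:pink}, suppose that $\A_{\bar\eta}\ne0$,
that each of its simple factors has a moduli image of dimension $\dim X$, and
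that $\G_{\bar\eta}$ has no nontrivial character. Outside a proper closed
subset of $X$, every algebraic point $x$ lying in a horizontal subgroup of
$\G_s$ of codimension at least $\dim X$ satisfies $\rho(x)=\dim X$, and $\A_s$
has the generic Mumford--Tate group.
\end{corollary}

\subsection{Ingredients and method of the proof}
We follow the strategy of Pila--Zannier \cite{PZ}. The rational object that we
count is the Mumford--Tate Lie algebra $\fm_b$ of the $1$-motive at a point
$b$, regarded as a point of a Grassmannian.

The arithmetic step is Theorem~\ref{thm:MT}: at bounded height, $\fm_b$ has
height polynomial in the degree of $b$. For the reductive part, Bruhat--Tits
theory gives a Galois-stable $\ell$-adic lattice in which the group has one of
finitely many shapes. The isogeny theorem places this lattice near the Tate
module, up to the centralizer. Integral forms of Faltings' theorem of this kind
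go back to Masser--W\"ustholz \cite{MW95}, and Richard--Yafaev use them for
Hecke orbits \cite{RY}. The unipotent radical of the Mumford--Tate group was
studied by Bertolin \cite{Bertolin}. We bound it through relations among
points of an abelian variety and among algebraic numbers.

The counting step is a variant of the semi-rational counting theorem of
\cite[\S7]{HP}. It shows that the Hodge locus of $\fm_b$ keeps meeting $X$ as
$\fm_b$ moves along a curve of bounded degree. This property is constructible
in $b$, by the principle used for flat leaves in \cite{BU} and
\cite[\S6]{ND}. If it holds on a dense set, it therefore holds at a Hodge
generic point. There Ax--Schanuel gives a normal quotient in which the
intersections are still atypical.

For Theorem~\ref{thm:horizontal} we combine the compactness argument of
\cite{Hab} with the quadratic nef compensation of \cite[\S4]{ND}, adapted to
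real limits of isotropic abelian subschemes.

\subsection{Organization}
Section~\ref{sec:families} fixes coordinates and recalls Ax--Schanuel.
Section~\ref{sec:MT} bounds Mumford--Tate groups, and
Section~\ref{sec:count} proves Theorem~\ref{thm:main}.
Section~\ref{sec:height} proves Theorem~\ref{thm:horizontal}. The last section
deduces the corollaries and gives an application to Pell equations.

\section{Marked families and Mumford--Tate groups}\label{sec:families}
\subsection{Universal families and coordinates}
We use the description of $\MM_{g,r}$ in \cite[\S4]{BE} and \cite[\S2]{ND}, at
a level divisible by $15$. A point consists of a principally polarized abelian
variety $A$ with level structure, a point $y=(p,q_1,\dots,q_r)$ of $A^{r+1}$,
and a nonzero vector in each Poincar\'e fibre $\mathcal P(p,q_i)$.
Equivalently, it is a semiabelian variety with a marked point $h$ above $p$.
When $g=0$ the abelian data are empty and $\GSp$ means the Tate torus.

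For $\chi\in\R^r$ put $q_\chi=\sum\chi_iq_i$. Let $u_{i,w}$ be minus the
logarithm of the canonical norm of the $i$th vector at a place $w$, and put
$u_{\chi,w}=\sum\chi_iu_{i,w}$. We write $u_\chi$ at the fixed complex place.

A \emph{marked family} is a smooth irreducible affine variety $B$ over a number
field $k_0\subset\C$, with a quasi-finite morphism to $\MM_{g,r}$ and connected
algebraic monodromy. Put $m=\dim B$. Let $E$ be the homology of its $1$-motive.
The graded pieces of $E$ are $\Q(0)$, $V=H_1(A,\Q)$ and $U=\Q(1)^r$, and its
Hodge filtration has one step $F=F^0E$. Let $P$ be the generic Mumford--Tate
group and $\fp$ its Lie algebra. Let $\fm_b\subseteq\fp$ be the Mumford--Tate
Lie algebra at $b$. We freely replace $B$ by dense affine opens and finite
\'etale covers, and enlarge $k_0$.

Over a ball in $B(\C)$, choose a flat integral splitting of the weight
filtration. Let $\W$ be the group of filtered automorphisms of $E$ that are
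trivial on the graded pieces. Then $\Lie\W=\VV\oplus U$, where
$\VV=H_1(A^{r+1},\Q)$. If $\psi$ is the polarization of $\VV$, the bracket is
given by
\begin{equation}\label{eq:bracket}
 \chi[a,a']=\pm\psi(a,S_\chi a'),\qquad
 S_\chi(p,q)=(q_\chi,\chi_1p,\dots,\chi_rp).
\end{equation}
The Deligne bigrading of $E_b$ is the image of the split bigrading under a
unique element
\[
 \exp(\by+\bc),\qquad \by\in\VV_\R,\quad \bc\in U_\C=\C^r .
\]
These coordinates are real-analytic in $b$. They identify a fibre of
$\MM_{g,r}\to\mathscr A_g$ with $\W(\Z)\backslash\exp(\VV_\R\oplus U_\C)$.
Signs are chosen so that $\by$ is a logarithm of $y$ and
$u_\chi=2\pi\operatorname{Im}\chi(\bc)$.

Rational subgroups have a simple form in these coordinates.

\begin{lemma}\label{lem:structure}
Let $Q\subseteq P$ be a connected rational subgroup containing the
Mumford--Tate group at $b$, whose image $G_Q$ in $\GSp(V)$ is reductive. There
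are $\gamma\in\W(\Q)$, a $G_Q$-stable $V_Q\subseteq\VV$, and $U_Q\subseteq U$
containing $[V_Q,V_Q]$, such that
\[
 \Lie Q=\Ad(\gamma)(\Lie G_Q\oplus V_Q\oplus U_Q),\qquad
 \exp(\by+\bc)\in\gamma\exp(V_{Q,\C}\oplus U_{Q,\C}).
\]
\end{lemma}
\begin{proof}
A rational Levi subgroup of $Q$ contains a lift of the weight cocharacter. This
lift splits the weight filtration. Since $\W$ acts simply transitively on
splittings, it is the conjugate of the chosen one by some $\gamma\in\W(\Q)$.
Thus $\Ad(\gamma)^{-1}\Lie Q$ is graded. The Deligne bigrading gives a second
lift in $Q_\C$. Two lifts are conjugate under the unipotent radical of $Q_\C$,
which gives the last assertion.
\end{proof}

Let $b$ be algebraic and $k=k_0(b)$. We note that $\operatorname{Gal}(\Qbar/k)$
acts on each $V\otimes\Q_\ell$ through the Mumford--Tate group of $A_b$.
Indeed, Frobenius eigenvalues are congruent to $1$ at all primes above $3$ and
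$5$, so they generate a torsion-free group. By Chebotarev's theorem the
$\ell$-adic monodromy group is then connected, and Deligne's theorem
\cite{Deligne} applies. In particular all endomorphisms of $A_b$ are defined
over $k$.

Over an isotropic abelian subvariety, the central coordinate is the logarithm
of an algebraic number. For $\by_0\in\VV_\R$ define $\bc_1$ by
\begin{equation}\label{eq:c1}
 \exp(-\by_0)\exp(\by+\bc)=\exp(\by-\by_0+\bc_1).
\end{equation}

\begin{lemma}\label{lem:xi}
Let $b$ be algebraic, and let $V_1$ be the homology of an abelian subvariety
$A_1\subseteq A_b^{r+1}$. Suppose that $\by-\by_0\in V_{1,\R}$ and that
$n\by_0\in2\VV_\Z$ for an integer $n\ge1$. If $\chi\in\Z^r$ annihilates
$[V_1,V_1]$, then $\xi_\chi=e^{4\pi in^2\chi(\bc_1)}$ lies in $k^*$, and
$-\log|\xi_\chi|_w=2n^2u_{\chi,w}(b)$ at every place.
\end{lemma}
\begin{proof}
The map $\exp(a+z)\mapsto\chi(z)$ is a character of $\exp(V_1\oplus U)$. It is
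trivial on $F^0V_1$ and half-integral on the integral points. Hence
$e^{4\pi i\chi(z)}$ is a holomorphic trivialization of
$\mathcal P(p,q_\chi)^{\otimes2}$ over $A_1$, compatible with the
rigidification. Such a trivialization is unique. It is therefore algebraic,
defined over $k$, and isometric for the canonical metrics.

By the same uniqueness, $(\by,\bc)\mapsto(n\by,n^2\bc)$ is the algebraic map
induced by $\mathcal P(np,nq_i)\simeq\mathcal P(p,q_i)^{\otimes n^2}$. It
multiplies each $u_{\chi,w}$ by $n^2$. As $\exp(n\by_0)\in\W(\Z)$, it sends $b$
to a point above $A_1$ at which the trivialization equals $\xi_\chi$.
\end{proof}

\subsection{Normal quotients and Ax--Schanuel}
We may assume that $B$ maps to the mixed Shimura variety of $P$. For a
connected rational $N\lhd P$ with Lie algebra $\fn$, the quotient morphism
$q_N$ is algebraic and defined over $\Qbar$
\cite[2.9, Chapters~9 and~11]{Pink90}. Put $e_N=m-\dim q_N(B)$. For a subspace
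$\fq\subseteq\fp_\C$ put
\[
 c(b,\fq)=\dim\fp_\C/(F^0_b\fp+\fq),\qquad c_N(b,\fq)=c(b,\fq+\fn).
\]
Then $c_N(b,\fm_b)$ is the codimension of $\langle q_N(b)\rangle$ in
$\langle q_N(B)\rangle$.

Call $b\in B(\C)$ \emph{very general} if $\fm_b=\fp$ and, for every $N$, the
fibre of $q_N$ has dimension $e_N$ at $b$. The other points lie in countably
many proper closed subsets. Near $b$, flat transport identifies all fibres of
$E$, and $F$ becomes a holomorphic map $\Phi$ to a Grassmannian.

\begin{theorem}[Mixed Ax--Schanuel \cite{GK,Chiu}]\label{thm:AS}
Let $Z\subseteq B(\C)$ be an irreducible analytic germ at a very general point
$b$. There is a connected rational $N\lhd P$ such that $\Phi(Z)$ lies in the
orbit $O=N(\C)\Phi(b)$ and
\[
 e_N\ge\dim Z+\dim O-\dim\Phi(Z)^{\Zar}.
\]
\end{theorem}

This is the form used in \cite[\S3.2]{ND}. The group $N$ is the connected
monodromy group of the Zariski closure $Y$ of $Z$, and it is normal in $P$ by
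\cite[Theorem~1 and its proof]{Andre}. The cited inequality has $\dim Y$ on the
left, and $\dim Y\le e_N$ because $q_N$ contracts $Y$.

\section{The height of a Mumford--Tate group}\label{sec:MT}
Fix a marked family, a number $R$, and an open ball $\Omega$ which is
relatively compact in a chart carrying a flat integral frame as above.

\begin{theorem}\label{thm:MT}
There is $\kappa>0$ with the following property. If $b\in\Omega$ is algebraic
of degree $D$ over $k_0$ and $\hgt(b)\le R$, then $\fm_b$ has a basis of
integral matrices with entries at most $(2D)^\kappa$ in absolute value.
\end{theorem}

Fix such a point, and write $A=A_b$ and $k=k_0(b)$. A rational number, vector
or matrix is \emph{controlled} if its numerators and denominators are at most
$(2D)^\kappa$, with $\kappa$ independent of $b$. A subspace or lattice is
controlled if it has a controlled basis. Sums, kernels and images of controlled
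objects are controlled, and a solvable controlled linear system has a
controlled solution.

\subsection{Transcendence estimates}
The Faltings height of $A$, the N\'eron--Tate height of $y$, and the toric
height $\sum_{i,w}n_w|u_{i,w}(b)|$ are bounded in terms of $R$. Here $n_w$ is
the normalized local degree; the last two are heights of adelic line bundles on
$B$ \cite[\S4.2]{ND}. We can therefore use the following known estimates.

\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=3em]
\item If $A'$ is $k$-isogenous to $A^{2g}$, there is a $k$-isogeny
$A^{2g}\to A'$ of controlled degree. This is the Masser--W\"ustholz isogeny
theorem, in the form \cite[Th\'eor\`eme~1.4]{GR14}.
\item The lattice $\End A$ is controlled. Its discriminant is controlled by
\cite{MW94,GR23}. Minkowski's theorem then gives a basis of polynomially
bounded Rosati norm, and on $\Omega$ this norm is comparable to the matrix
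norm.
\item Given boundedly many elements of $A^{r+1}(k)$, or of $k^*$, with heights
at most $(2D)^\kappa$, their lattice of relations is controlled. Masser
\cite{Masser} bounds generators of this lattice polynomially in these heights,
the order of the torsion subgroup, and the inverse of the least positive
height. The last two are polynomial in $D$. This is classical for $k^*$, and
for $A$ it is contained in \cite{GR14,BG}.
\end{enumerate}

\subsection{The reductive part}
Let $G\subseteq\GSp(V)$ be the Mumford--Tate group of $A$, with Lie algebra
$\fg$. Let $\mathcal C$ be the commutant of $\End A$ in $\End(V_\Z)$; it is
controlled by (T2). Let $\mathcal R_\ell\subseteq\End(T_\ell A)$ be the
$\Z_\ell$-span of the Galois image. By Faltings' theorem \cite{Faltings},
$\mathcal R_\ell\otimes\Q=\mathcal C\otimes\Q_\ell$. The isogeny theorem makes
this equality integral; compare \cite{MW95,GR23}.

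\begin{lemma}\label{lem:tate}
There is a controlled integer $\Delta\ge1$ with
$\Delta\mathcal C\subseteq\mathcal R_\ell$ for every $\ell$.
\end{lemma}
\begin{proof}
Put $\widehat T=\prod T_\ell A$ and $\mathcal R=\prod\mathcal R_\ell$. With
Galois acting by left multiplication, $\End\widehat T$ is the Tate module of
$A^{2g}$. Its open submodule $\mathcal L_j=\mathcal R+j!\End\widehat T$ is the
Tate module of a $k$-isogenous abelian variety. By (T1) there is an equivariant
injection $\End\widehat T\to\mathcal L_j$ of controlled index $\Delta_j$. It
commutes with $\mathcal R$, hence with $\mathcal C$. Its image is thus a left
$\mathcal C$-module containing $\Delta_j\cdot1$, so
$\Delta_j\mathcal C\subseteq\mathcal L_j$. The bound for $\Delta_j$ is
independent of $j$. Take for $\Delta$ a value occurring infinitely often.
\end{proof}

This compares the Tate module with a lattice adapted to $G$.

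\begin{proposition}\label{prop:reductive}
The subspace $\fg\subseteq\End V$ is controlled.
\end{proposition}
\begin{proof}
Over $\Qbar$, the group $G$ belongs to one of finitely many conjugacy classes
in $\mathrm{GL}_{2g}$. This is true of the semisimple group $G^{\mathrm{der}}$.
Moreover, $G$ is generated by $G^{\mathrm{der}}$ and conjugates of the Hodge
cocharacter. These have weights $0,1$ and can be taken in a fixed maximal torus
of the normalizer of $G^{\mathrm{der}}$. In each class choose a split
$\Q$-group $G_0$ whose Chevalley model acts on $\Z^{2g}$.

The trace form is nondegenerate on $\fg$. Let $\pi$ be the corresponding
projector of $\End V$ onto $\fg$, and define $\pi_0$ likewise for $G_0$. Since
$\fg_\R$ is stable under adjunction for the Hodge metric, $\pi$ is orthogonal
for that metric. Its entries are therefore bounded on $\Omega$. It remains to
bound its denominator.

Let $d$ be the absolute discriminant of the trace form on $\mathcal C$, and put
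$n=d\Delta$. This is a nonzero controlled integer. Fix $\ell$. Let $\OO$ be the
ring of integers of a sufficiently large finite extension of $\Q_\ell$, and
write $L=T_\ell A\otimes\OO=\OO^{2g}$. There is a matrix $\gamma_0$ with
$G=\gamma_0G_0\gamma_0^{-1}$ such that $L'=\gamma_0L$ is Galois-stable. Indeed,
the compact Galois image fixes a rational point of the extended Bruhat--Tits
building of $G_0$. After a ramified extension, that point is conjugate under
$G_0$ to the Chevalley vertex; compare \cite[Lemma~2.4]{Larsen}.

Choose a maximal order $\mathcal M\supseteq\mathcal C\otimes\OO$. Traces are
integral on $\mathcal M$, so $d\mathcal M\subseteq\mathcal C\otimes\OO$.
Lemma~\ref{lem:tate} gives $n\mathcal M\subseteq\mathcal R_\ell\otimes\OO$, and
hence
\[
 n\mathcal ML\subseteq L\subseteq\mathcal ML,\qquad
 n\mathcal ML'\subseteq L'\subseteq\mathcal ML'.
\]
We may assume that $\mathcal M$ is a product of matrix rings over $\OO$. Any
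two full $\mathcal M$-lattices in the same space are then isomorphic. Thus
$z\mathcal ML'=\mathcal ML$ for some $z$ commuting with $\mathcal C$, and hence
with $G$. The matrix $\gamma=z\gamma_0$ conjugates $G_0$ to $G$, and
$nL\subseteq\gamma L\subseteq n^{-1}L$. From
$\pi=\Ad(\gamma)\pi_0\Ad(\gamma)^{-1}$ we see that $n_0n^4\pi$ is
$\ell$-integral, where $n_0$ is a common denominator of the finitely many
$\pi_0$. This holds for every $\ell$.
\end{proof}

\subsection{The unipotent radical}
The remaining two weights are governed by linear and multiplicative relations.

\begin{proof}[Proof of Theorem~\ref{thm:MT}]
By (T2) and (T3), the lattice of endomorphisms of $A^{r+1}$ that kill $y$ has a
controlled basis $(\phi_i)$. The space $V_1=\bigcap\ker\phi_i\subseteq\VV$ is
the homology of the smallest abelian subvariety containing a nonzero multiple
of $y$. The vector $\by$ is bounded on $\Omega$, so the integral vectors
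$\phi_i\by$ are controlled. Choose a controlled $\by_0\in\VV$ with
$\phi_i\by_0=\phi_i\by$ for all $i$, and a controlled $n\ge1$ with
$n\by_0\in2\VV_\Z$. The vector $\bc_1$ of \eqref{eq:c1} has polynomially
bounded norm.

The lattice $\Xi=\{\chi\in\Z^r:\chi[V_1,V_1]=0\}$ is controlled. By
Lemma~\ref{lem:xi}, the homomorphism $\chi\mapsto\xi_\chi$ takes a controlled
basis of $\Xi$ to elements of $k^*$ of polynomially bounded height. Its kernel
$\Xi_1$ is controlled by (T3). Let $U_1\subseteq U$ be the annihilator of
$\Xi_1$. Since $2n^2\chi(\bc_1)\in\Z$ for $\chi\in\Xi_1$, there is a controlled
$\bc_0\in U$ with $\bc_1-\bc_0\in U_{1,\C}$. We claim that
\begin{equation}\label{eq:MT}
 \fm_b=\Ad\bigl(\exp(\by_0+\bc_0)\bigr)(\fg\oplus V_1\oplus U_1).
\end{equation}
The theorem then follows from Proposition~\ref{prop:reductive}.

The right side is the Lie algebra of a rational subgroup through which the
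Deligne bigrading of $E_b$ factors. It therefore contains $\fm_b$. Apply
Lemma~\ref{lem:structure} to the Mumford--Tate group at $b$, obtaining
$\gamma$, $V_Q\subseteq V_1$ and $U_Q\subseteq U_1$. Since
$\by\in\VV+V_{Q,\R}$, the minimality of $V_1$ gives $V_Q=V_1$. Consequently
$\exp(-\by_0)\gamma$ is a rational point of $\exp(V_1\oplus U)$. An integral
$\chi$ annihilating $U_Q$ lies in $\Xi$ and defines a character of that group.
Applying this character to \eqref{eq:c1} gives $\chi(\bc_1)\in\Q$. A nonzero
multiple of $\chi$ thus lies in $\Xi_1$. Hence $U_Q=U_1$, which proves
\eqref{eq:MT}.
\end{proof}

\section{Moving Hodge loci and point counting}\label{sec:count}
\subsection{Graded pairs and normal quotients}
Let $\fq$ be a subspace of $\End E_\C$. We call $(F,\fq)$ a \emph{graded pair}
if $\fq$ contains a projector with kernel $F$. The Hodge cocharacter shows that
$(\Phi(b),\fq)$ is graded whenever $\fq\supseteq\fm_b$. The \emph{type} of the
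pair consists of the dimensions of $\fq$, of $\fq\cap\Hom(E/F,F)$, and of the
image $\fq F$ of $\fq$ in the tangent space $\Hom(F,E/F)$. The projectors with
kernel $F$ form a coset of $\Hom(E/F,F)$. Hence the graded pairs of one type
form a locally closed algebraic set $\II$, invariant under $\mathrm{GL}(E_\C)$.
We fix a type and consider only subspaces $\fq\subseteq\fp_\C$.

A graded pair cuts a normal orbit in at least the expected codimension, even
when $\fq$ is not a Lie algebra.

\begin{lemma}\label{lem:tangent}
Let $F=\Phi(b)$, $(F,\fq)\in\II$ and $O=N(\C)F$. The set
$\{F'\in O:(F',\fq)\in\II\}$ has dimension at most
$\dim O-c(b,\fq)+c_N(b,\fq)$ at $F$.
\end{lemma}
\begin{proof}
Take a component through $F$. Near a general point $F'$ of it, choose
projectors $\mu\in\fq$ with kernel $F'$, varying holomorphically.
Differentiating $\mu f=0$ for $f\in F'$ gives $\dot f\equiv-\dot\mu f$ modulo
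$F'$. As $\dot\mu\in\fq$, the tangent space of the component lies in
$\fq F'\cap\fn F'$. This intersection has dimension
$\dim\fq F'+\dim O-\dim(\fq+\fn)F'$. The first term is fixed by the type, and
$\dim(\fq+\fn)F'\ge\dim(\fq+\fn)F$ by semicontinuity.
\end{proof}

We now let $\fq$ move. For a closed algebraic subset $C$ of the Grassmannian of
$\fp_\C$, define over a flat chart the analytic set
\[
 \JJ(C)=\{(b',\fq'):\ \fq'\in C,\ (\Phi(b'),\fq')\in\ol\II\}.
\]
Near a pair of the fixed type, $\ol\II$ coincides with $\II$.

\begin{definition}
Let $j\ge0$ and $\delta\ge1$. A pair $(b,\fq)$ with $(\Phi(b),\fq)\in\II$ is
\emph{$(j,\delta)$-movable} if there is $C\ni\fq$, cut out by forms of degree
$\delta$ in the Pl\"ucker coordinates, such that $(b,\fq)$ is isolated in its
fibre of $\JJ(C)\to B$ and
\[
 \dim_{(b,\fq)}\JJ(C)\ge\max\{1,\ \dim C+j\}.
\]
\end{definition}

The property persists when $\delta$ increases. On a dense open of $B$, it is
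explained by finitely many normal subgroups.

\begin{proposition}\label{prop:movable}
Given $j$ and $\delta$, there are a proper closed $B_1\subsetneq B_\C$ and
finitely many connected rational $N\lhd P$ with $e_N\ge1$, such that every
$(j,\delta)$-movable pair with $b\notin B_1$ satisfies, for one of these $N$,
\begin{equation}\label{eq:movable}
 c_N(b,\fq)\ge c(b,\fq)+j-e_N.
\end{equation}
\end{proposition}
\begin{proof}
Suppose first that $b$ is very general. Take a component of the germ $\JJ(C)$
of largest dimension. It is finite over $B$, so its image is an irreducible
germ $Z$ of the same dimension. Let $N$ and $O$ be given by
Theorem~\ref{thm:AS}. The chosen germ maps into an irreducible component of
$\II\cap(O\times C)$ through $(\Phi(b),\fq)$. Projecting that component to $C$
and using Lemma~\ref{lem:tangent}, we obtain
\[
 \dim\Phi(Z)^{\Zar}\le\dim C+\dim O-c(b,\fq)+c_N(b,\fq).
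\]
Theorem~\ref{thm:AS} now gives \eqref{eq:movable} and $e_N\ge\dim Z\ge1$.

The flat bundles attached to $E$, $\fp$ and $\fn$ are algebraic, and so is $F$.
Consider triples $(b,\fq,I)$, where $I$ is a space of forms of degree $\delta$
defining $C$ in the fibre over $b$. They form an algebraic variety. We claim
that those witnessing movability form a constructible subset. The type, the
dimension of $C$ and the isolation condition are constructible. The germ
$\JJ(C)$ is defined by the equations of $\ol\II$ and the flat extensions of the
forms in $I$. The jets of these equations depend algebraically on the triple. A
germ has dimension at least $s$ if and only if, for every $n$, its $n$th
infinitesimal neighbourhood has length at least $\binom{n+s}s$. Each of these
is a closed rank condition, and the claim follows.

Split this constructible set into finitely many irreducible locally closed
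pieces. Let $B_1$ be the closure of the images of the pieces that do not
dominate $B$. On a dominating piece, \eqref{eq:movable} is a closed condition
for each $N$. By the first paragraph, these countably many closed sets, with
$e_N\ge1$, cover all points above very general $b$. A complex variety is not a
countable union of proper closed subsets, so one of them is the whole piece.
\end{proof}

\subsection{Counting rigid pairs}
Keep the ball $\Omega$ of Section~\ref{sec:MT}. The height of a rational
subspace is the multiplicative height of its Pl\"ucker point. We use the main
lemma of Pila--Wilkie \cite[Proposition~6.2]{PW}. For a definable family of
subsets of $\R^i$ of dimension less than $i$, and $\eps>0$, the rational points
of height at most $T$ in any member lie on $O(T^\eps)$ hypersurfaces of bounded
degree.

\begin{proposition}\label{prop:count}
For every $\eps>0$ there is $\delta$ with the following property. Consider the
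pairs $(b,\fq)$ of the fixed type with $b\in\Omega$ and $\fq$ rational of
height at most $T$, which are not $(0,\delta)$-movable. They involve only
$O(T^\eps)$ points $b$.
\end{proposition}
\begin{proof}
We prove this for the pairs with $\fq$ in an irreducible subvariety $Y$ of the
Grassmannian, uniformly for $Y$ of dimension $i$ and bounded degree. We argue
by induction on $i$. The sets $\JJ(Y)$ over $\Omega$ form a family definable in
$\R_{\mathrm{an}}$. Let $Y_b\subseteq Y$ be the fibre of $\JJ(Y)$ over $b$; it
is Zariski closed.

Suppose that $Y_b=Y$. Taking $C=\{\fq\}$ in the definition, we see that
$(b,\fq)$ is isolated in $\JJ(\{\fq\})$. Hence $b$ is isolated in the definable
set $\{b':Y_{b'}=Y\}$. The number of such points is uniformly bounded. This
settles $i=0$.

Suppose that $Y_b\ne Y$. Intersect $Y$ with $i-1$ general hyperplanes through
$\fq$. This gives a curve $C$ of bounded degree meeting $Y_b$ in a finite set.
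If $\JJ(Y)$ had dimension at least $i$ at $(b,\fq)$, then $\JJ(C)$ would have
positive dimension there. For large $\delta$ this is excluded. So $\fq$ lies in
the image $Y'\subseteq Y$ of the locus where $\JJ(Y)$ has local dimension less
than $i$. The set $Y'$ is definable uniformly in $Y$.

On each standard affine chart meeting $Y$, choose $i$ coordinates that are
algebraically independent on $Y$. The projection of $Y'$ to $\C^i$ lies in
countably many locally closed analytic hypersurfaces. Its real points have
measure zero in $\R^i$, and so form a definable set of dimension less than $i$.
By the main lemma, the subspaces $\fq$ in question lie on $O(T^{\eps/2})$
proper irreducible subvarieties of $Y$ of bounded degree. Apply the induction
hypothesis to these, with $\eps/2$.
\end{proof}

\subsection{Induction through normal quotients}
We can now combine the arithmetic and geometric estimates.

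\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a counterexample $X$ of least dimension $m$. A point has no atypical
subvariety, so $m\ge1$. The ambient variety is dominated by the mixed Shimura
variety of a subdatum of $\MM_{g,r}$. A multisection over $X$ gives a marked
family $B$, finite \'etale over a dense open of $X$. Let $N_0$ be the identity
component of the kernel of the map from $P$ to the ambient group. If $b$ lies
over $x$, then $c_{N_0}(b,\fm_b)$ is the codimension of $\langle x\rangle$ in
$\langle X\rangle$.

We claim that there are $j$, $\delta$ and a Zariski-dense set of algebraic
points $b$ of bounded height, each belonging to a $(j,\delta)$-movable pair
with
\begin{equation}\label{eq:goal}
 \fq\supseteq\fm_b+\fn_0,\qquad c(b,\fq)+j>m.
\end{equation}
For some $j$, a dense set of points of bounded height lies on atypical
subvarieties of dimension $j$.

Suppose that $j\ge1$. Lift a branch of such a subvariety to a germ $Z$ at $b$.
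Let $\fq$ be the sum of $\fn_0$ and the generic Mumford--Tate Lie algebra of
$Z$. Atypicality gives \eqref{eq:goal}. Along $Z$, the space $\fq$ is a Hodge
subvariation containing the Hodge projectors, so the type is constant. Thus
$C=\{\fq\}$ shows that the pair is $(j,1)$-movable.

Suppose that $j=0$. Put $\fq_b=\fm_b+\fn_0$. For some $R$, the set $\Sigma$ of
algebraic points with $\hgt(b)\le R$ and $c(b,\fq_b)>m$ is dense. Hodge classes
of $1$-motives are absolute \cite{Deligne,Brylinski}, so Galois conjugates of
special subvarieties are special. After enlarging $k_0$, the set $\Sigma$ is
therefore Galois-stable.

Embed $B$ as a closed subvariety of affine space. By the height bound, at least
half of the $D$ conjugates of any $b\in\Sigma$ lie in a fixed compact subset of
$B(\C)$. Cover it by finitely many balls $\Omega$. A fixed positive proportion
of the conjugates lie in one ball and give pairs of one type. By
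Theorem~\ref{thm:MT}, their subspaces $\fq_b$ have height at most
$(2D)^{\kappa'}$. Apply Proposition~\ref{prop:count} with $\eps=1/(2\kappa')$.
When $D$ is large, some conjugate gives a $(0,\delta)$-movable pair. By
Northcott's theorem this applies to all but finitely many Galois orbits in
$\Sigma$. The resulting points are dense, because finitely many conjugates of
their closure cover those orbits. This proves the claim.

By Proposition~\ref{prop:movable}, a single $N$ with $e_N\ge1$ satisfies
\eqref{eq:movable} on a dense subset of these points. Put $N'=N_0N$, and let
$X'$ be the closure of $q_{N'}(B)$. At these points
\[
 c_{N'}(b,\fm_b)\ge c_N(b,\fq)\ge c(b,\fq)+j-e_N>m-e_N\ge\dim X'.
\]
Their images are dense in $X'$, have bounded height, and lie on special
subvarieties of codimension greater than $\dim X'$ in $\langle X'\rangle$. The
ambient variety of $X'$ is of semiabelian type, and $\dim X'<m$. This
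contradicts the choice of $X$.
\end{proof}

\section{Canonical heights and horizontal intersections}\label{sec:height}
Let $X$ be as in Theorem~\ref{thm:horizontal}. We replace it by a marked family
$B$ over which all geometric generic endomorphisms of the abelian part $\A$ are
defined. We may assume $m\ge1$. Put
$v(N)=\frac12\dim\gr_{-1}\fn+\dim\gr_{-2}\fn$, so that $v(P/N)=v(P)-v(N)$.

\subsection{Real limits of horizontal special subvarieties}
We work with the adelic line bundles of Yuan--Zhang \cite{YZ}. Omitting the bar
denotes the geometric adelic class. For a symmetric
$\alpha\in\End(\A^{r+1})_\Q$, let $\ol L(\alpha)$ be half the pullback of the
canonically metrized Poincar\'e bundle by $(y,\alpha y)$. It is linear in
$\alpha$, and nef when $\alpha$ is positive definite
\cite[Theorem~6.1.1]{YZ}. Its height $h_\alpha$ and curvature $\omega(\alpha)$
extend linearly to real $\alpha$. For $\alpha\ge0$, the form $\omega(\alpha)$
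is semipositive with kernel $\ker d(\alpha\by)$.

For rational $\chi$, the marked vectors trivialize $\ol L(S_\chi)$ on $B$. They
represent it by an adelic divisor $\ol D_\chi$ with Green functions
$u_{\chi,w}$, so $dd^cu_\chi=\omega(S_\chi)$. As in \cite[\S4.2]{ND}, put
$\ol T_\chi=\max(\ol D_\chi,-\ol D_\chi)$. Fix a nef model bundle $\ol H$, with
$H$ ample on a compactification of $B$, whose height satisfies $h_H\ge1$.

For $0\le s\le r$, let $\Lambda_s$ be the set of tuples
$\lambda=(\alpha,\chi_1,\dots,\chi_s)$ in which $\alpha$ is a real symmetric
idempotent, the $\chi_i\in\R^r$ are orthonormal, and
\begin{equation}\label{eq:Lambda}
 (1-\alpha)S_{\chi_i}(1-\alpha)=0,\qquad
 \tfrac12\dim_\R\ker\alpha+r-s\le v(P)-m.
\end{equation}
The kernel is taken in $\VV_\R$. The set $\Lambda_s$ is compact. For any tuple
with $\alpha$ symmetric, put
\[
 f_\lambda(b)=h_\alpha(b)+\sum_{i=1}^s\sum_wn_w|u_{\chi_i,w}(b)|.
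\]
Adelic heights are $O(h_H)$. So, for tuples in a bounded set,
\begin{equation}\label{eq:lipschitz}
 |f_\lambda-f_{\lambda'}|\le C\,|\lambda-\lambda'|\,h_H .
\end{equation}

These functions detect the intersections under consideration.

\begin{lemma}\label{lem:vanish}
If an algebraic point $b$ lies on a horizontal special subvariety of
codimension at least $m$, then $f_\lambda(b)=0$ for some $s$ and some
$\lambda\in\Lambda_s$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:structure} to the generic group $Q$ of the special
subvariety. Since $G_Q=G_P$, the space $V_Q$ is the kernel of a rational
symmetric idempotent $\alpha$ of $\A^{r+1}$. Let the $\chi_i$ be an orthonormal
basis of the annihilator of $U_Q$. Then \eqref{eq:bracket} and the bound on the
codimension give \eqref{eq:Lambda}.

Write $\gamma=\exp(\by_0+\bc_0)$. As $\alpha\by=\alpha\by_0$ is rational,
$h_\alpha(b)=0$. For integral $\chi$ annihilating $U_Q$, the number
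$\chi(\bc_1)=\chi(\bc_0)$ is rational. Thus $\xi_\chi$ is a root of unity, and
Lemma~\ref{lem:xi} gives $u_{\chi,w}(b)=0$ for every $w$.
\end{proof}

Nondegeneracy gives transversality for every real parameter.

\begin{lemma}\label{lem:transverse}
Let $\lambda\in\Lambda_s$, and let $a$ be the maximal rank of
$\omega=\omega(\alpha)$. At some point of $B(\C)$, the form $\omega$ has rank
$a$ and $\omega+\sum_idu_{\chi_i}\wedge d^cu_{\chi_i}$ is positive definite.
\end{lemma}
\begin{proof}
Put $V_1=\ker\alpha$ and $U_1=\bigcap\ker\chi_i$. Where $\omega$ has rank $a$,
the level sets $\alpha\by=\by_0$ are complex submanifolds. On such a level set,
$\exp(-\by_0)\Phi$ stays in the orbit of a split filtration under the complex
points of $\exp(V_1\oplus U)\rtimes(G_P\cap\mathrm{Sp})$. By \eqref{eq:Lambda},
$\chi_i$ defines a character of this group, and it is trivial on the stabilizer
of the filtration. Hence $\chi_i(\bc_1)$ is holomorphic on the level set. Its
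imaginary part is $u_{\chi_i}/2\pi$.

Suppose the lemma is false. On some open set, the functions $\chi_i(\bc_1)$
then have constant rank less than $m-a$ along the level sets. Through a very
general point of this open set there is a complex curve germ $Z$ on which
$\alpha\by$ and all $\chi_i(\bc_1)$ are constant. Thus $\Phi(Z)$ lies in a
fixed translate of an orbit of $\exp(V_1\oplus U_1)\rtimes G_P$. The fibres of
this orbit over the pure flag variety have dimension at most $v(P)-m$.

Take $N$ and $O$ from Theorem~\ref{thm:AS}. The fibres of $O$ over its pure
image have dimension $v(N)$. Therefore $e_N\ge1$ and
\[
 e_N\ge1+v(N)-(v(P)-m)=1+m-v(P/N).
\]
This contradicts \eqref{eq:nondeg}.
\end{proof}

\subsection{Nef compensation and the height bound}
We use three facts about adelic line bundles. The maximum of nef bundles with
identified restrictions to $B$ is nef \cite[Lemma~4.1]{ND}. A top intersection
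number of the geometric parts of integrable bundles equals the total mass of
the product of their curvatures \cite[Lemma~5.4.4]{YZ}. Finally, let $\ol M$ be
nef and $\eta>0$ rational with $M^m>m\eta\,M^{m-1}H$. Then Siu's inequality
gives $h_{\ol M}\ge\eta h_H-O(1)$ on a dense open
\cite[Theorem~5.2.2 and Lemma~5.2.10]{YZ}.

\begin{proposition}\label{prop:height}
Every $\lambda\in\Lambda_s$ has a neighbourhood $\mathcal U$ such that, on a
dense open of $B$, the zeros of the functions $f_{\lambda''}$ with
$\lambda''\in\mathcal U$ have uniformly bounded height.
\end{proposition}
\begin{proof}
Keep the notation of Lemma~\ref{lem:transverse}. The constants $C_i$ and $c_i$
below are positive and independent of the rational number $\eps\in(0,1)$. By
the first condition in \eqref{eq:Lambda}, there is a rational $C_0$ with
\begin{equation}\label{eq:positive}
 \alpha+\theta\eps S_{\chi_i}+C_0\eps^2>0\qquad(|\theta|\le1).
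\end{equation}
Given $\eps$, take a rational tuple $\lambda'=(\alpha',\chi'_i)$ with
$\alpha'>0$, so close to $\lambda$ that \eqref{eq:positive} still holds. Taking
the maximum over $\theta=\pm1$ shows that
\[
 \ol M=\ol L(\alpha')+\sum_{i=1}^s
 \bigl(\ol L(\alpha')+\eps\ol T_{\chi'_i}+C_0\eps^2\ol L(1)\bigr)
\]
is nef. We claim that, for $\lambda'$ sufficiently close to $\lambda$,
\begin{equation}\label{eq:volumes}
 M^m\ge c_1\eps^{m-a},\qquad M^{m-1}H\le C_1\eps^{m-a-1}.
\end{equation}

Replace $|u_{\chi'_i}|$ at the archimedean places by $|u_{\chi'_i}-t|+|t|$,
with $t$ real. The resulting bundle is again a sum of maxima of nef bundles,
and its geometric part is still $M$. The same holds for rational convex
combinations of these bundles. Up to additive constants, convex combinations of
the functions $|u-t|$ approximate $\varphi(u)=\sqrt{1+u^2}$ uniformly on
compact sets. Let $\Omega$ be a small ball around the point of
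Lemma~\ref{lem:transverse}. The total-mass formula and the continuity of
Monge--Amp\`ere measures \cite{BT} give
\[
 \liminf_{\lambda'\to\lambda}M^m\ge\int_\Omega\nu^m,\qquad
 \nu=\omega+\sum_i\bigl(\omega+\eps\,dd^c\varphi(u_{\chi_i})
 +C_0\eps^2\omega(1)\bigr).
\]
Since $|\varphi'|\le1$ and $\varphi''>0$, \eqref{eq:positive} gives
$\nu\ge\omega+c_2\eps\sum du_{\chi_i}\wedge d^cu_{\chi_i}$ on $\Omega$. The
first bound in \eqref{eq:volumes} follows from Lemma~\ref{lem:transverse}.

Every adelic class is dominated by a multiple of $H$. By the triangle
inequality, this is uniform for the $T_{\chi'_i}$. Hence $M$ is dominated by
the nef class $M_1=(s+1)L(\alpha')+C_2\eps H$, and $M^{m-1}H\le M_1^{m-1}H$. As
$\lambda'\to\lambda$, the right side tends to
\[
 \int_{B(\C)}\bigl((s+1)\omega+C_2\eps\,\omega_H\bigr)^{m-1}\wedge\omega_H,
\]
where $\omega_H$ is the curvature of $\ol H$. This is $O(\eps^{m-a-1})$ because
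$\omega^{a+1}=0$. The claim is proved.

By \eqref{eq:volumes}, $h_{\ol M}\ge c_3\eps h_H-O(1)$ on a dense open. The
open set and the error term depend on $\eps$ and $\lambda'$. At a zero of
$f_{\lambda''}$, \eqref{eq:lipschitz} gives
\[
 h_{\ol M}\le(s+1)f_{\lambda'}+C_3\eps^2h_H
 \le C_4\bigl(|\lambda'-\lambda''|+\eps^2\bigr)h_H.
\]
Fix $\eps$ with $C_4\eps<c_3/4$. Then choose $\lambda'$ and $\mathcal U$ so
that $C_4|\lambda'-\lambda''|<c_3\eps/4$ for all $\lambda''\in\mathcal U$. The
two inequalities bound $h_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horizontal}]
Lemma~\ref{lem:vanish}, Proposition~\ref{prop:height} and the compactness of
the $\Lambda_s$ give $\hgt(x)\le R$ outside a proper closed subset. By
Theorem~\ref{thm:main}, after enlarging this subset we also have
$\codim\langle x\rangle\le\dim X$. Since $\langle x\rangle\subseteq T$ and
$\codim T\ge\dim X$, the two equalities follow.
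\end{proof}

\section{Subgroups and Pell equations}
\subsection{Subgroups of semiabelian schemes}
We first pass from $X\subseteq\G$ to the universal family. By
\cite[Proposition~2.3 and Lemma~2.4]{ND}, after shrinking, a finite cover and
an isogeny, $X$ dominates a marked family $B$ whose group $P$ contains
\[
 K=\Hom(\Q(0),W_{-1}E).
\]
These operations preserve $\rho$, horizontal subgroups and boundedness of
heights. The inclusion $K\subseteq P$ turns subgroups into special
subvarieties.

\begin{lemma}\label{lem:subgroup}
Suppose that $h(b)$ lies in an algebraic subgroup $\mathcal H\subseteq\G_b$ of
codimension $c$. Then $b$ lies on a special subvariety of codimension at least
$c$ in $\langle B\rangle$. It can be chosen horizontal if $\mathcal H$ is
horizontal.
\end{lemma}
\begin{proof}
Choose $n\ge1$ with $nh(b)\in\mathcal H^0$. The homology $E'\subseteq E_b$ of
$[n\Z\to\mathcal H^0]$ is a Hodge substructure, and $\dim E/(F+E')=c$. Let $Q$
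be the identity component of its stabilizer in $P$. It contains the
Mumford--Tate group at $b$, and so defines a special subvariety through $b$.
Choose $f\in F\cap E'_\C$ lifting $1\in\Q(0)$. The map
$\fp_\C\to E/(F+E')$, $z\mapsto zf$, is surjective because $K\subseteq P$. It
annihilates $F^0\fp+\Lie Q$, which gives the bound on the codimension.

A rational lift of the weight cocharacter to the Mumford--Tate group at $b$
splits $E$ and $E'$ compatibly. Its centralizer in $P$ is a Levi subgroup. If
$\mathcal H$ is horizontal, the graded pieces of $E'$ are $G_P$-stable. This
Levi subgroup then lies in $Q$, so $G_Q=G_P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pink}]
If $\rho(x)>\dim X\ge\dim B$, Lemma~\ref{lem:subgroup} places the image of $x$
on an atypical subvariety. Apply Theorem~\ref{thm:main} to the closure of the
image of $B$ in $\MM_{g,r}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maxvar}]
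Here $\dim B=\dim X$. We verify \eqref{eq:nondeg}. Suppose that $e_N\ge1$. The
subvariation $V^N$ is locally constant on the fibres of $q_N$. It is the
homology of an abelian subscheme with fewer than $\dim X$ moduli, so $V^N=0$.
The image of $N$ in $G_P$ is reductive, and hence
$[\fn,\gr_{-1}\fp]=\gr_{-1}\fp$. By normality, $\gr_{-1}\fn=\gr_{-1}\fp$.

The brackets of this space span $U$. Otherwise, \eqref{eq:bracket} and
$K\subseteq P$ would give a nonzero integral $\chi$ for which the
$q_\chi$-projection of $\gr_{-1}\fp$ vanishes. Then $q_\chi$ would be torsion,
by Lemma~\ref{lem:structure}, and $\G_{\bar\eta}$ would have a nontrivial
character. Thus $v(P/N)=0$, and \eqref{eq:nondeg} holds.

By Lemma~\ref{lem:subgroup} and Theorem~\ref{thm:horizontal}, outside a proper
closed subset $\langle b\rangle$ is horizontal of codimension $\dim X$. In
particular, $\A_b$ has the generic Mumford--Tate group. Applying the lemma to
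the closure of $\Z x$ gives $\rho(x)\le\dim X$, and hence equality.
\end{proof}

\subsection{Gluing ratios at the nodes}
We use the nodal curves of \cite[\S8.1]{ND}. Let $S/\Qbar$ be smooth and
irreducible of dimension $g\ge1$. Let $y^2=Q_s(x)$ be a family of curves of
genus $g$, with $Q_s$ monic of degree $2g+2$, carrying $r$ pairs of distinct
conjugate points $a_i^\pm$. Identifying each pair gives a generalized Jacobian,
marked by the class $\delta=[\infty_--\infty_+]$.

If $A^2-Q_sC^2=1$ has a polynomial solution with $C\ne0$, then $f=A+yC$ has
divisor $n(\infty_--\infty_+)$ with $n\ne0$. The gluing ratios
$f(a_i^+)/f(a_i^-)$ are the toric coordinates of $n\delta_s$, up to inversion.
In \cite{ND} their heights are bounded below. Our results exclude relations
among them.

\begin{corollary}
Suppose that the geometric generic Jacobian is simple with $g$ moduli, that the
classes $[a_i^+-a_i^-]$ are linearly independent over $\Z$, and that $\delta$
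is relatively nonspecial. Outside a proper closed subset of $S$, at every
algebraic parameter where the Pell equation is solvable, the gluing ratios are
multiplicatively independent and the Jacobian has the generic Mumford--Tate
group.
\end{corollary}
\begin{proof}
The classes $[a_i^+-a_i^-]$ are the extension parameters, so the generic
generalized Jacobian has no nontrivial character. At a solvable parameter,
$\delta_s$ lies in a subgroup whose identity component is the torus. This
subgroup is horizontal of codimension $g=\dim S$. By
Corollary~\ref{cor:maxvar}, the Mumford--Tate group of the Jacobian is generic
and $\rho(\delta_s)=g$. The latter says that $n\delta_s$ generates a
Zariski-dense subgroup of the torus.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).
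\bibitem{BU} G.~Baldi and D.~Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, preprint.
\bibitem{BCGT} F.~Barroero, L.~Capuano, T.~Ge and F.~Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.
\bibitem{BT} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).
\bibitem{Bertolin} C.~Bertolin, \emph{The Mumford--Tate group of $1$-motives}, Ann. Inst. Fourier \textbf{52} (2002).
\bibitem{BE} D.~Bertrand and B.~Edixhoven, \emph{Pink's conjecture on unlikely intersections and families of semi-abelian varieties}, J. \'Ec. polytech. Math. \textbf{7} (2020).
\bibitem{BG} V.~Bosser and \'E.~Gaudron, \emph{Logarithmes des points rationnels des vari\'et\'es ab\'eliennes}, Canad. J. Math. \textbf{71} (2019).
\bibitem{Brylinski} J.-L.~Brylinski, \emph{``$1$-motifs'' et formes automorphes}, Publ. Math. Univ. Paris VII \textbf{15} (1983).
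\bibitem{Chiu} K.~C.~T.~Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, Math. Ann. (2025).
\bibitem{DO} C.~Daw and M.~Orr, \emph{Quantitative reduction theory and unlikely intersections}, Int. Math. Res. Not. (2022).
\bibitem{DR} C.~Daw and J.~Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compos. Math. \textbf{154} (2018).
\bibitem{Deligne} P.~Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. \textbf{900}, Springer, 1982.
\bibitem{Faltings} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).
\bibitem{GH} Z.~Gao and P.~Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.
\bibitem{GK} Z.~Gao and B.~Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. (2024).
\bibitem{GR14} \'E.~Gaudron and G.~R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. \textbf{163} (2014).
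\bibitem{GR23} \'E.~Gaudron and G.~R\'emond, \emph{Nouveaux th\'eor\`emes d'isog\'enies}, M\'em. Soc. Math. Fr. \textbf{176} (2023).
\bibitem{Ge} T.~Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, preprint, 2024.
\bibitem{GuHuang} Gu and Huang, preprint, 2024; definitions and conjectures as quoted in \cite{ND}.
\bibitem{Hab} P.~Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. \textbf{176} (2009).
\bibitem{HP} P.~Habegger and J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).
\bibitem{Kuehne} L.~K\"uhne, \emph{The bounded height conjecture for semiabelian varieties}, Compos. Math. \textbf{156} (2020).
\bibitem{Larsen} M.~Larsen, \emph{Maximality of Galois actions for compatible systems}, Duke Math. J. \textbf{80} (1995).
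\bibitem{Masser} D.~Masser, \emph{Linear relations on algebraic groups}, New advances in transcendence theory, Cambridge Univ. Press, 1988.
\bibitem{MW94} D.~Masser and G.~W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. \textbf{215} (1994).
\bibitem{MW95} D.~Masser and G.~W\"ustholz, \emph{Refinements of the Tate conjecture for abelian varieties}, Abelian varieties (Egloffstein, 1993), de Gruyter, 1995.
\bibitem{ND} K.-H.~Nguyen-Dang, \emph{Torsion, Betti rank, and small points in semiabelian schemes}, arXiv:2609.14927.
\bibitem{OpenAI} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{PW} J.~Pila and A.~J.~Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006).
\bibitem{PZ} J.~Pila and U.~Zannier, \emph{Rational points in periodic analytic sets and the Manin--Mumford conjecture}, Rend. Lincei Mat. Appl. \textbf{19} (2008).
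\bibitem{Pink90} R.~Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften \textbf{209}, 1990.
\bibitem{Pink05} R.~Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.
\bibitem{RY} R.~Richard and A.~Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, Publ. Math. IH\'ES (2025).
\bibitem{YZ} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, 2026; numbering as in \cite{ND}.
\bibitem{Zilber} B.~Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. \textbf{65} (2002).
\end{thebibliography}
\end{document}
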